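\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\nc}{\newcommand}
\nc{\CC}{\mathbb C}\nc{\LL}{\mathbb L}\nc{\DD}{\mathbb D}
\nc{\cD}{\mathcal D}\nc{\cE}{\mathcal E}\nc{\cF}{\mathcal F}\nc{\cG}{\mathcal G}
\nc{\cL}{\mathcal L}\nc{\cM}{\mathcal M}\nc{\cN}{\mathcal N}\nc{\cO}{\mathcal O}
\nc{\cR}{\mathcal R}\nc{\cV}{\mathcal V}
\nc{\fg}{\mathfrak g}\nc{\fn}{\mathfrak n}\nc{\dg}{\check{\mathfrak g}}\nc{\dG}{\check G}
\nc{\hv}{h^\vee}\nc{\ux}{{\underline x}}\nc{\RG}{\mathrm R\Gamma}
\nc{\Bun}{\mathrm{Bun}}\nc{\LS}{\mathrm{LS}}\nc{\Op}{\mathrm{Op}}\nc{\KL}{\mathrm{KL}}
\nc{\Ran}{\mathrm{Ran}}\nc{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Loc}{Loc}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
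\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}

\title{The chiral homology of the chiral Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compute the chiral homology of the chiral Hecke algebra of Beilinson--Drinfeld, twisted by a topologically trivial irreducible local system, in genus at least two and at every non-critical integer level. It lives in one degree, where it is a non-zero multiple of the Hecke eigensheaf. Above the critical level the multiplicity spaces extend to a maximal Cohen--Macaulay sheaf on the stack of local systems, whose singular support is governed by the nilpotent chiral Hecke algebras.
\end{abstract}

The chiral Hecke algebra was invented by Beilinson and Drinfeld as a source of automorphic sheaves; see \cite{Bei06,Sha09}. It extends an affine vertex algebra of integer level and carries an action of the Langlands dual group. One can therefore twist it by a local system $\sigma$ on a curve, and the chiral homology of the twist is a Hecke eigensheaf with eigenvalue $\sigma$. The construction does not say whether this eigensheaf is holonomic, in which degrees it lives, or even whether it is non-zero. As far as we know, these questions have been answered only for tori. Ye \cite{Ye25} recently placed the algebra in a family indexed by nilpotent orbits. By taking twisted global sections of automorphic sheaves for the projective line, he identified many members of the family with extensions of simple affine vertex algebras. Here we answer the three questions for simply connected almost simple groups in genus $g\geqslant2$, and we show where Ye's orbits enter the answer.

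The problem amounts to computing the coherent cohomology of the eigensheaf $\cF_\sigma$ twisted by a power of the theta bundle $\cL$. We find that it behaves like the cohomology of a non-degenerate line bundle on an abelian variety. For example, for $\mathrm{SL}_n$, $k\neq-n$ and $d=(n^2-1)(g-1)$,
\[
\dim H^i(\Bun,\cF_\sigma\otimes\cL^k)=
\begin{cases}
n^g\,|k+n|^{d}&\text{if }k>-n\text{ and }i=0,\\
n^g\,|k+n|^{d}&\text{if }k<-n\text{ and }i=d,\\
0&\text{otherwise.}
\end{cases}
\]
In particular, at the levels below critical considered by Beilinson and Drinfeld, the ordinary conformal blocks vanish. The eigensheaf appears in the $d$-th chiral homology.

The main point is the vanishing. We use the geometric Langlands equivalence \cite{GLC}, which describes localization only at the critical level. There we show that higher cohomology disappears once a full level structure is added, because the space of oper structures on an affine curve is formally smooth. To leave the critical level, we write a positive power of $\cL$ as the chiral homology of an integrable vacuum module. Tensoring with this module raises the level, and above the critical level taking invariants under the arc group is exact. The cohomology we want thus becomes a colimit of complexes in non-positive degrees. This is in the spirit of the translation argument of Beilinson--Bernstein and of the coset construction of Goddard--Kent--Olive.

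The argument also applies at reducible local systems. It shows that the multiplicity spaces are the fibres of a maximal Cohen--Macaulay sheaf. The failure of this sheaf to be locally free is measured by nilpotent orbits. We show that these are bounded by the largest orbit for which Ye's algebra is non-zero, and that the bound is attained on a very general curve.

\textbf{Conventions.} We work over $\CC$. The curve $X$ is smooth, projective and connected, of genus $g\geqslant2$. The group $G$ is almost simple and simply connected, with dual Coxeter number $\hv$ and dual group $\dG$. Long roots have square length~2. Categories and functors are derived, and \emph{connective} means concentrated in cohomological degrees $\leqslant0$. D-modules are left D-modules, with the t-structure of the underlying $\cO$-modules. The level $k$ is an integer, and we always write $m=k+\hv$.

\medskip
Let $\Bun$ be the stack of $G$-bundles on $X$, of dimension $d=(g-1)\dim G$. Let $\cL$ be the positive generator of its Picard group, so that the canonical bundle is $\cL^{-2\hv}$. Put $\cD_k=\cD\otimes\cL^{-k}$ and, for a complex of D-modules $\cF$,
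\[
\Theta_k(\cF)=\RG(\Bun,\cF\otimes\cL^k)=\RHom(\cD_k,\cF).
\]
For a non-empty finite set $\ux\subset X$, let $J=\prod_{x\in\ux}G(\hat\cO_x)$ and let $\Bun^\ux\to\Bun$ be the $J$-torsor of formal trivializations. A representation $W$ of $J$ gives a quasi-coherent sheaf $\underline W$ on $\Bun$. Let $\KL_k$ be the category of $J$-integrable modules of level $k$ over the affine Lie algebra at $\ux$. The localization functor satisfies $\Loc(\Ind W)=\cD\otimes\cL^{-k}\otimes\underline W$. In particular the vacuum module $V^k$ goes to $\cD_k$. We write $L_k$ for the simple quotient of $V^k$.

Let $\LS$ be the stack of de Rham $\dG$-local systems. It is a classical local complete intersection of dimension $2d$ \cite{BD}, smooth at irreducible local systems. Its closed points are the semisimple local systems, and each has an open neighbourhood which is the quotient of an affine scheme by $\dG$ \cite{Sim94}. The topologically trivial local systems form an irreducible component $\LS^\circ$ \cite{Li93}, which contains the affine space $\Op$ of opers on $X$. Let
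\[
\LL:\mathrm{D\text{-}mod}(\Bun)\xrightarrow{\ \sim\ }\mathrm{IndCoh}_{\mathrm{Nilp}}(\LS)
\]
be the Langlands equivalence, normalized by $\LL(\cD_{-\hv})=\cO_\Op$. Put $\cE_k=\LL(\cD_k)$. For an irreducible $\sigma:\mathrm{pt}\to\LS$, the eigensheaf $\cF_\sigma=\LL^{-1}(\sigma_*\CC)$ is a holonomic D-module in degree zero; see (C) below.

Let $\cR_\sigma$ be the factorizable D-module on the affine Grassmannian corresponding to the regular representation $\cO(\dG)$ twisted by $\sigma$. The twisted \emph{chiral Hecke algebra} is the convolution $\cR_\sigma*V^k$, that is, the level $k$ global sections of $\cR_\sigma$. Below the critical level it is the algebra of Beilinson--Drinfeld. Above it, it is the twist of Ye's algebra for the zero orbit, in general a complex. Its chiral homology, as the $G$-bundle varies, is the complex of D-modules
\[
C_{k,\sigma}=\int_\Ran\Loc(\cR_\sigma*V^k)=\int_\Ran\cR_\sigma*\cD_k ,
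\]
where $\int_\Ran$ denotes homology over the Ran space. The second equality holds because localization commutes with convolution \cite{BD}. The chiral homology of a commutative algebra is the algebra of functions on its horizontal sections \cite[\S4.6]{BD04}. Hence $\int_\Ran\cR_\sigma$ acts on the spectral side by tensoring with $\sigma_*\CC$, and we get
\begin{equation}\label{eq:C}
\LL(C_{k,\sigma})=\sigma_*\CC\otimes\cE_k .
\end{equation}
For irreducible $\sigma$ it follows that
\begin{equation}\label{eq:fibre}
C_{k,\sigma}=\cF_\sigma\otimes\sigma^*\cE_k,\qquad\Theta_k(\cF_\sigma)=(\sigma^*\cE_k)^* .
\end{equation}

Finally let $A$ be the coarse space of a general Hitchin fibre for $G$. It is an abelian variety of dimension $d$, on which $\cL$ induces an ample line bundle \cite{Fal93}. Put
\[
N_m=h^0(A,\cL^{|m|})=|m|^d\,h^0(A,\cL)\qquad(m\neq0).
\]

\begin{thm*}
Let $m=k+\hv\neq0$, and let $\sigma\in\LS^\circ$ be irreducible.
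\begin{enumerate}
\item The space $H^i(\Bun,\cF_\sigma\otimes\cL^k)$ has dimension $N_m$ if $m>0$ and $i=0$, or if $m<0$ and $i=d$. It is zero otherwise.
\item One has $C_{k,\sigma}\simeq\cF_\sigma^{\oplus N_m}$ if $m>0$, and $C_{k,\sigma}\simeq\cF_\sigma^{\oplus N_m}[d]$ if $m<0$.
\item If $m>0$, then $\cE_k$ is a maximal Cohen--Macaulay coherent sheaf on $\LS$, of rank $N_m$ on $\LS^\circ$. In particular $C_{k,\tau}\neq0$ for every $\tau\in\LS^\circ$, reducible or not.
\end{enumerate}
\end{thm*}

The proof uses three properties of $\LL$. We write $\Psi$ for the t-exact functor from ind-coherent to quasi-coherent sheaves. It preserves spaces of maps to bounded below objects.

(A) By \cite[I--III, V]{GLC}, $\LL$ commutes with extension of the ground field and with the derived spherical Hecke category at a point. For a parabolic subgroup with Levi factor $M$, it intertwines the constant term functor $q_*p^!$ with the spectral functor $q_*p^!$, up to a shift and a translation of $\Bun_M$. The components of $\Bun_M$ correspond to the weights of the centre of $\check M$.

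(B) Let $\Op_\ux$ be the ind-scheme of monodromy-free opers on the punctured discs at $\ux$. It is the union of a sequence of classical affine schemes $Y_n$ under finitely presented closed embeddings. Let $\Op_\ux^{\mathrm{gl}}$ be the derived ind-scheme of local systems on $X$ with an oper structure on $X-\ux$, and consider
\[
\Op_\ux\xleftarrow{\ \ev\ }\Op_\ux^{\mathrm{gl}}\xrightarrow{\ r\ }\LS .
\]
By \cite{FG09} and \cite[II]{GLC}, there is a t-exact equivalence $\Phi$ from $\KL_{-\hv}$ to ind-coherent sheaves on $\Op_\ux$, and
\[
\Psi\circ\LL\circ\Loc\simeq r_*\circ\ev^*\circ\Phi .
\]
For finite-dimensional $W$, the object $\Phi(\Ind W)$ is a coherent sheaf on some $Y_n$.

(C) If $\LL(\cF)$ is set-theoretically supported at a closed point, then $\cF$ has nilpotent singular support \cite{AGKRRV}. Complexes with nilpotent singular support are stable under truncation. On them $\Psi\circ\LL$ is t-exact up to a fixed shift, and up to this shift $\cF_\sigma$ lies in degree zero for irreducible $\sigma$; see \cite{FR25} and \cite[I]{GLC}. With our normalization the shift is zero. Indeed, for an oper $\chi$ one has $\cF_\chi=\cD_{-\hv}\otimes_{\cO(\Op)}\CC_\chi$, which lies in degree zero by \cite{BD}.

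\medskip
We begin with two finiteness statements, needed because $\Bun$ is not quasi-compact. The first is a weight estimate of the kind used in \cite{TW09,DG15}. Let $T$ be the tangent complex of $\Bun$.

\begin{lem}\label{weights}
Let $m>0$. There is a quasi-compact open $U\subset\Bun$ such that
\[
\RG(\Bun,\cM\otimes\cL^k)\xrightarrow{\ \sim\ }\RG(U,\cM\otimes\cL^k)
\]
whenever $\cM$ is a complex of D-modules or one of the complexes $\Sym^nT\otimes\cL^{\hv}$. In particular $\cD_k$ is compact, and $\cE_k$ is a bounded coherent complex.
\end{lem}

\begin{proof}
Let $S$ be a Harder--Narasimhan stratum, with dominant slope $\lambda$. Call it \emph{deep} if $\langle\alpha,\lambda\rangle>2g-2$ for some simple root $\alpha$. Almost all strata are deep. Take for $U$ an open finite union of strata containing all the others. It suffices to show that cohomology with supports in a deep stratum $S$ vanishes.

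Let $P$ be the maximal parabolic attached to $\alpha$, with Levi factor $M$ and nilradical $\fn$. For a bundle $E$ in $S$, the slopes of $\fn_E$ exceed $2g-2$, so $H^1(X,\fn_E)=H^0(X,\fn_E^-)=0$. Thus $E$ is induced from $M$, and $S$ is the preimage in $\Bun_P$ of a stratum $S_M\subset\Bun_M$. The map $q:S\to S_M$ is a gerbe for a unipotent group with Lie algebra $H^0(X,\fn_E)$.

Choose a central cocharacter $\gamma$ of $M$ with positive weights on $\fn$. It acts on $E$ by automorphisms. Put $a=(\gamma,\lambda)>0$ and $b=(g-1)\langle2\rho,\gamma\rangle>0$. We have $\sum_{\beta>0}\langle\beta,\gamma\rangle\langle\beta,\lambda\rangle=\hv a$. By Riemann--Roch, the weights of $\gamma$ on
\[
\det H^0(X,\fn_E),\qquad\det H^1(X,\fn_E^-),\qquad\cL_E
\]
are $\hv a-b$, $-\hv a-b$ and $-a$. The last follows from the first two because $\det T=\cL^{2\hv}$. The normal bundle $\nu$ of $S$ has weights $\leqslant0$, and its part of non-zero weight is $H^1(X,\fn^-_E)$. The restriction $\cM|_S$ also has weights $\leqslant0$. For a D-module they are all zero, and on $\Sym^nT$ they are at most the weight of $\det H^0(X,\fn_E)$.

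The local cohomology of $\cM\otimes\cL^k$ along $S$ has an exhaustive filtration by shifts of
\[
\cM|_S\otimes\cL^k\otimes\det\nu\otimes\Sym^j\nu .
\]
These complexes have weights at most $-ma-b<0$. The functor $q_*$ is computed by a Chevalley complex, which only lowers weights. Since $\gamma$ is central in all automorphism groups of $S_M$, a complex on $S_M$ with negative weights has no cohomology.
\end{proof}

Call $\cF$ a \emph{test object} if $\cG=\LL(\cF)$ is a connective perfect complex, set-theoretically supported at one closed point $\sigma$. For irreducible $\sigma$ the eigensheaf $\cF_\sigma$ is an example.

\begin{lem}\label{star}
A test object is the $*$-extension of a bounded complex on a quasi-compact open substack.
\end{lem}

\begin{proof}
It is compact, hence bounded on quasi-compact opens. Let $H=\Aut(\sigma)$, a reductive group, and let $\check P$ be a parabolic subgroup of $\dG$. Since $\cG$ is perfect and the stacks of local systems are Gorenstein, $p^!\cG$ is coherent. It is supported on the $\check P$-reductions of $\sigma$. As $\sigma$ is semisimple, the tangent space to the variety of these reductions is a quotient of $\mathrm{Lie}\,H$. So they form finitely many $H$-orbits, all closed. The stabilizer of a reduction surjects, with unipotent kernel, onto the automorphism group of the induced $\check M$-local system. Hence $q_*p^!\cG$ is coherent, and it has only finitely many central weights.

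By (A), the constant term of $\cF$ vanishes on almost all components of $\Bun_M$. For a deep stratum $i:S\to\Bun$, its $!$-restriction to $S_M$ is $q_*i^!\cF$, and here $q_*$ is an equivalence on D-modules. For a maximal parabolic, only finitely many dominant slopes have a given degree in $\pi_1(M)$. Thus $i^!\cF=0$ for almost all strata.
\end{proof}

The next lemma is the vanishing theorem at the critical level. It holds, with the same proof, over any algebraically closed extension of $\CC$.

\begin{lem}\label{crit}
For a test object $\cF$, the complex $\RG(\Bun^\ux,\cF\otimes\cL^{-\hv})$ is connective.
\end{lem}

\begin{proof}
Let $Z$ be the derived fibre of $r$ at $\sigma$. It classifies oper structures on $\sigma|_{X-\ux}$. Give $\dg$ its principal grading. The deformations of an oper structure are controlled by the complex
\[
\dg/\dg_{\geqslant0}\xrightarrow{\ \nabla\ }(\dg/\dg_{\geqslant-1})\otimes\Omega
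\]
on $X-\ux$, twisted by the Borel reduction. The graded pieces of $\nabla$ are the $\cO$-linear maps $\mathrm{ad}\,f:\dg_j\to\dg_{j-1}$ for $j\leqslant-1$, where $f$ is a principal nilpotent. These are surjective, and $X-\ux$ is affine. So the complex has no higher cohomology, over any affine base and with any module of coefficients. Therefore $Z$ is formally smooth in the derived sense.

By \cite[\S9.1]{GR14}, a formally smooth derived ind-scheme which is locally almost of finite type and is a countable union of schemes is classical. Every map to $Z$ from an affine scheme with bounded structure sheaf thus factors through a classical closed subscheme. Now $Z$ is the union of the derived affine schemes $Z_n=Z\times_{\Op_\ux}Y_n$. Fix $i>0$ and apply this to the truncation of $Z_n$ in degrees $\geqslant-i$. We obtain $n'\geqslant n$ such that
\begin{equation}\label{eq:pro}
H^{-i}\cO(Z_{n'})\longrightarrow H^{-i}\cO(Z_n)\quad\text{is zero.}
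\end{equation}

We claim that for every coherent sheaf $\cN$ on some $Y_n$, every class in $\Ext^i(r_*\ev^*\cN,\cG)$ with $i>0$ is killed by a surjection $\cN'\to\cN$ of such sheaves. This property of $\cG$ is stable under extensions, direct summands and the shift $[1]$. Every irreducible representation of $\Aut(\sigma)$ is a summand of $\sigma_*\CC$. So we may replace $\cG$ by $\sigma_*\CC$. We may also take $\cN=\cO_{Y_n}$, since $Y_n$ is affine. By base change, the Ext group is then dual to $H^{-i}\cO(Z_n)$. By \eqref{eq:pro}, the choice $\cN'=\cO_{Y_{n'}}$ proves the claim.

Now take a class $c$ of degree $i>0$ in the complex of the lemma. By Lemma~\ref{star}, it comes from
\[
H^i(\Bun,\cF\otimes\cL^{-\hv}\otimes\underline W)=\Ext^i(\Loc\Ind W^*,\cF)
\]
for a finite-dimensional subrepresentation $W\subset\cO(J)$. By (B) and the claim, this class is killed by a surjection of modules $M'\to\Ind W^*$. Choose a finite-dimensional $J$-stable subspace $W'^*\subset M'$ which maps onto $W^*$. The class is then killed by the injection $W\to W'$. Since $\cO(J)$ is an injective representation, $W\subset\cO(J)$ factors through $W'$. Hence $c=0$.
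\end{proof}

At the critical level the invariants of $J$ are not exact, so Lemma~\ref{crit} does not descend to $\Bun$. The following well-known fact removes this obstruction at higher levels.

\begin{lem}\label{proj}
If $m>0$, then $H^i(J,N)=0$ for all $i>0$ and every module $N$ in the heart of $\KL_k$.
\end{lem}

\begin{proof}
The module $N$ is a sum of quotients of modules with finite Weyl filtrations. So the sum $L_0$ of the Sugawara operators at the points of $\ux$ acts locally finitely. On the Weyl module with highest weights $(\lambda_x)$, its eigenvalues lie in $\sum_x(\lambda_x,\lambda_x+2\rho)/2m+\mathbb Z_{\geqslant0}$. They are non-negative, and zero occurs only on the vacuum vector of the vacuum module. The generalized kernel of $L_0$ on $N$ is therefore killed by positive modes and contains only trivial representations of the copies of $\fg$. So it equals $N^J$, and $N\mapsto N^J$ is exact on the heart. Restriction to $J$ preserves injectives, since induction is exact. The lemma follows.
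\end{proof}

To pass from one level to the other we use the integrable vacuum algebra $L_m$. Twisting by the universal bundle gives a family $\underline{L_m}$ of factorization algebras over $\Bun$. Its $!$-fibre at $\ux\in\Ran$ is the sheaf attached to the representation $L_m^{\otimes\ux}$ of $J$.

\begin{lem}\label{res}
For $m>0$, there is an isomorphism of quasi-coherent complexes
\[
\int_\Ran\underline{L_m}\simeq\cL^m\otimes H^0(\Bun,\cL^m)^*,
\]
and $H^0(\Bun,\cL^m)\neq0$.
\end{lem}

\begin{proof}
The coinvariants of $L_m$ are dual to the non-zero finite-dimensional space $H^0(\Bun,\cL^m)$; see \cite{KNR94,Tel98}. The higher chiral homology of $L_m$ vanishes by Rozenblyum's theorem \cite{Roz21}. The same holds after twisting by any bundle $E$ over an algebraically closed field. Indeed, chiral homology depends only on the algebra over $X-x$ and on its fibre at $x$ as a module \cite[\S4.4]{BD04}. The bundle $E$ is trivial on $X-x$. The module at $x$ is then the twist of $L_m$ by an element of the loop group, which is isomorphic to $L_m$ by integrability.

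The left side is connective, and its $H^0$ is the sheaf of coinvariants, a quotient of the differential operators on $\cL^m$. Applying operators to global sections gives a map to the right side. This map is surjective on fibres, since a section is determined by its jets at one point. By the first paragraph it is an isomorphism on all derived fibres at field-valued points, hence an isomorphism.
\end{proof}

\begin{lem}\label{main}
If $m>0$ and $\cF$ is a test object, then $\Theta_k(\cF)$ is connective.
\end{lem}

\begin{proof}
By Lemma~\ref{star}, the functor $\RG(\Bun,\cF\otimes\cL^{-\hv}\otimes-)$ commutes with colimits. Applying it to $\underline{L_m}$ gives a complex of D-modules $\cM$ on $\Ran$, and Lemma~\ref{res} gives
\[
\Theta_k(\cF)\otimes H^0(\Bun,\cL^m)^*\simeq\int_\Ran\cM .
\]
The $!$-fibre of $\cM$ at a geometric point $\ux$ is
\[
\RG\bigl(J,\ \RG(\Bun^\ux,\cF\otimes\cL^{-\hv})\otimes L_m^{\otimes\ux}\bigr).
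\]
The coefficient complex is bounded, and it is connective by Lemma~\ref{crit}. Its cohomology groups are $J$-integrable modules of level $-\hv+m=k$ for the diagonal action. By Lemma~\ref{proj}, the fibre is connective.

It remains to see that connective fibres at all geometric points force $\int_\Ran\cM$ to be connective. This complex is a colimit of the de Rham homologies
\[
\RG(X^n,\Omega^\bullet\otimes\cM_n)[2n],
\]
where $\cM_n$ is the pullback of $\cM$. The $\cO$-module fibres of $\cM_n$ are the fibres just considered. The local cohomology of $\cO$ at a point of codimension $c$ is a union of finite length modules placed in degree $c$. Hence that of $\Omega^p\otimes\cM_n$ lies in degrees $\leqslant c$. The filtration by codimension shows that $\RG(X^n,\Omega^p\otimes\cM_n)$ lies in degrees $\leqslant n$. As $p\leqslant n$, each de Rham homology is connective, and so is their colimit.
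\end{proof}

We can now prove the theorem. Suppose first that $m>0$, and let $\cE_k^\vee=\mathrm R\mathcal Hom(\cE_k,\cO)$. It is bounded and coherent because $\LS$ is Gorenstein. Let $\sigma$ be a closed point, with neighbourhood $\mathrm{Spec}(R)/\dG$. Choose a finite-dimensional subrepresentation of $R$ generating the ideal of the orbit $\sigma$, and let $K$ be its Koszul complex. For each finite-dimensional representation $V$ of $\dG$, the complex $K\otimes V$ defines a test object. By Lemma~\ref{main},
\[
\RHom(\cE_k,K\otimes V)=(\cE_k^\vee\otimes_RK\otimes V)^{\dG}
\]
is connective. So $\cE_k^\vee\otimes_RK$ is connective, and by Nakayama's lemma so is $\cE_k^\vee$ near $\sigma$. Every non-empty closed substack contains a closed point. Hence $\cE_k^\vee$ is connective.

Next we check that $\cE_k$ is connective. Otherwise its top cohomology sheaf gives a non-zero map $\cE_k\to\sigma_*\CC[-n]$, with $n>0$ and $\sigma$ closed. Let $\LL(\cF')$ be the image of $\sigma_*\CC$ under the right adjoint of the inclusion $\mathrm{IndCoh}_{\mathrm{Nilp}}\subset\mathrm{IndCoh}$. It is supported at $\sigma$. By (C), $\LL(\tau^{<0}\cF')$ lies in negative degrees, so it has no non-zero map to $\sigma_*\CC$. By adjunction $\tau^{<0}\cF'=0$. But adjunction also gives a non-zero map $\cD_k\to\cF'[-n]$, which is impossible since $\cD_k$ is connective.

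The dual of a connective complex lies in degrees $\geqslant0$. By biduality, both $\cE_k$ and $\cE_k^\vee$ are therefore sheaves. This says that $\cE_k$ is maximal Cohen--Macaulay. In particular it is locally free on the irreducible locus, and its rank on the irreducible part of $\LS^\circ$ is constant.

We compute this rank at an oper $\chi$. Put $Q=\Theta_k(\cD_{-\hv})$. By Lemma~\ref{weights}, the order filtration on $Q$ is exhaustive, with associated graded
\[
\bigoplus_n\RG(\Bun,\Sym^nT\otimes\cL^m).
\]
By \cite{HL16,AGP16}, this complex lies in degree zero and is the space of sections of $\cL^m$ on the stack of semistable Higgs bundles. The Hitchin map is proper on the moduli space of these \cite{Fal93}. So this is a finite module of rank $N_m$ over the functions on the Hitchin base, which form the associated graded of $\cO(\Op)$ by \cite{BD}. Thus $Q$ is a finite $\cO(\Op)$-module of rank $N_m$. The complex $\Theta_k(\cF_\chi)=Q\otimes_{\cO(\Op)}\CC_\chi$ then has Euler characteristic $N_m$. By \eqref{eq:fibre}, this is the rank of $\cE_k$. The support of $\cE_k$ is closed, so it contains all of $\LS^\circ$. With \eqref{eq:C} and \eqref{eq:fibre}, this proves the theorem for $m>0$.

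The other levels are $k'=-k-2\hv$ with $k+\hv>0$. Verdier duality gives $\DD\cD_{k'}=\cD_k[d]$. It takes an eigensheaf for $\sigma$ to one for the Chevalley twist $\sigma'$ of $\sigma$. The eigensheaves for $\sigma'$ are the multiples of $\cF_{\sigma'}$, and $\DD$ is an involution, so $\DD\cF_\sigma=\cF_{\sigma'}$. Therefore
\[
\Theta_{k'}(\cF_\sigma)=\RHom(\cF_{\sigma'},\cD_k)[d]=\RHom(\sigma'_*\CC,\cE_k)[d].
\]
Near $\sigma'$ the stack $\LS$ is smooth of dimension $2d$, and $\cE_k$ is a vector bundle of rank $N_m$. So this complex is $\CC^{N_m}[-d]$. Formula \eqref{eq:fibre} completes the proof.\qed

\medskip
The number $N_m$ is easy to evaluate from spectral curves, as in \cite{BNR89}. For $\mathrm{SL}_n$ and $\mathrm{Sp}_{2n}$, the bundle $\cL|_A$ is restricted from the principal polarization on the Jacobian of the spectral curve. Complementary abelian subvarieties have polarizations of the same degree. For $\mathrm{SL}_n$, the complement of $A$ is the Jacobian of $X$ with $n$ times its principal polarization. For $\mathrm{Sp}_{2n}$, it is the Jacobian of the quotient of the spectral curve by its involution, with twice its principal polarization. That quotient has genus $1+n(2n-1)(g-1)$. This gives the following values.
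\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{lcc}
G&m&N_m\\\hline
\mathrm{SL}_n&k+n&n^g\,|m|^{(n^2-1)(g-1)}\\
\mathrm{Sp}_{2n}&k+n+1&2\,|2m|^{n(2n+1)(g-1)}\,/\,4^{n(g-1)}\\\hline
\end{array}
\]

We turn to the singularities of $\cE_k$. From now on $m>0$ and $\ux$ is a single point $x$. The derived Satake equivalence identifies the spherical Hecke category with the equivariant modules over $\Sym(\dg[-2])$ supported on the nilpotent cone \cite{BF08,AG15}. A closed invariant subset $Y$ of the cone thus gives a local cohomology functor $\Gamma_Y$ on $\KL_k$ and on $\mathrm{D\text{-}mod}(\Bun)$. It commutes with $\Loc$, and
\[
\Gamma_Y\Gamma_{Y'}=\Gamma_{Y\cap Y'},\qquad\ker\Gamma_{Y\cup Y'}=\ker\Gamma_Y\cap\ker\Gamma_{Y'} .
\]
Say that an object \emph{lies over} $Y$ if it is fixed by $\Gamma_Y$. Equivalently, it has no non-zero map to an object of $\ker\Gamma_Y$. The singular support of $\cE_k$ consists of pairs $(\sigma,e)$, where $e$ is a horizontal nilpotent section of $\dg_\sigma$. By (A) and \cite[\S12]{AG15}, $\cD_k$ lies over $Y$ if and only if all these $e$ take values in $Y$.

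For a nilpotent orbit $O$, Ye's algebra at level $k$ is $\cV_{k,O}=\cF_O*V^k$. Here $\cF_O$ corresponds, after shearing, to the direct image of the structure sheaf under $\dG\times S_O\to\dg^*$, with $S_O$ a Slodowy slice. Let $\Delta_k=H^0\Loc(L_k)$ be the sheaf of coinvariants of the simple affine vertex algebra. It is a quotient of $\cD_k$.

\begin{thm*}
Let $m>0$. There is a nilpotent orbit $O_k$ with the following properties.
\begin{enumerate}
\item The algebra $\cV_{k,O}$ is non-zero if and only if $O\subset\overline{O_k}$.
\item Every point $(\sigma,e)$ of the singular support of $\cE_k$ has $e\in\overline{O_k}$.
\item One has $\Gamma_Y\Delta_k=0$ whenever $O_k\not\subset Y$.
\item If $(X,x)$ is very general, then $\Delta_k\neq0$, and the singular support of $\cE_k$ contains a point with $e\in O_k$.
\end{enumerate}
\end{thm*}

We need one more lemma. For $Y=\{0\}$ on $\Bun$ it is due to F{\ae}rgeman and Raskin \cite{FR25}. Like the argument of \cite{Ye25}, its proof detects orbits with tilting sheaves.

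\begin{lem}\label{serre}
In either category, if $\Gamma_YN=0$, then $\Gamma_Y$ kills all subquotients of the cohomology objects of $N$.
\end{lem}

\begin{proof}
We may assume that $Y$ is an orbit closure. Let $\mathcal T$ be a tilting perverse sheaf on the affine Grassmannian for the Iwahori stratification. Convolution with $\mathcal T$ takes spherical objects to objects equivariant for the pro-unipotent radical of the Iwahori subgroup. It is t-exact, by the argument of \cite{BBM04}. Indeed, convolution with a costandard sheaf on the affine flag variety is an affine direct image, hence right t-exact. Convolution with a standard sheaf is inverse to such a functor, hence left t-exact. The sheaf $\mathcal T$ has filtrations by the direct images of both kinds.

It remains to choose $\mathcal T$ so that this functor has the same kernel as $\Gamma_Y$. Its composite with its right adjoint is convolution with the inner endomorphism object of $\mathcal T$ in the spherical category. This object is constructible, so it corresponds to a perfect module. The cohomology of that module is
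\[
\bigoplus_{V\in\mathrm{Irr}\,\dG}V\otimes\Ext^\bullet(\mathcal T*\mathrm{IC}_V,\mathcal T).
\]
By \cite{ABG04}, this is the self-Ext algebra, over the small quantum group, of the corresponding tilting module. By Bezrukavnikov's proof of the Humphreys conjecture \cite[\S3.2]{Bez06}, every orbit closure is the support of such an algebra. Choose $\mathcal T$ with support $Y$. A perfect module with support $Y$ generates the tensor ideal of all modules supported on $Y$, so the two kernels agree.
\end{proof}

To prove the second theorem, we first show that
\begin{equation}\label{eq:iff}
V^k\text{ lies over }Y\iff\Gamma_YL_k\neq0 .
\end{equation}
The direct implication holds because $V^k\to L_k$ is non-zero. Conversely, suppose that $\Gamma_YL_k\neq0$ and $\Gamma_YN=0$. By Lemma~\ref{serre}, $L_k$ is not a subquotient of any $H^iN$. Every non-zero quotient of $V^k$ surjects onto $L_k$, so $\Hom(V^k,H^iN)=0$. The functor $\RHom(V^k,-)$ is t-exact by Lemma~\ref{proj}, since it commutes with colimits and Weyl modules generate the connective objects. Hence $\RHom(V^k,N)=0$, which proves \eqref{eq:iff}.

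The sets $Y$ satisfying the left side of \eqref{eq:iff} are stable under intersection, so there is a smallest one. By the right side it is not a union of two smaller closed invariant subsets. It is thus the closure of an orbit, which we call $O_k$.

The map $\dG\times S_O\to\dg^*$ is smooth and affine. The nilpotent orbits in its image are those whose closure contains $O$. By faithful flatness, $\cF_O*V^k=0$ exactly when $V^k$ lies over the union of the other orbits. This gives (1). Since $\cD_k=\Loc(V^k)$ lies over $\overline{O_k}$, we get (2). If $O_k\not\subset Y$, then $\Gamma_Y$ kills $L_k$, hence $\Loc(L_k)$, hence $\Delta_k$ by Lemma~\ref{serre}. This is (3). If moreover $\Delta_k\neq0$, the surjection $\cD_k\to\Delta_k$ shows that $\cD_k$ does not lie over $\overline{O_k}-O_k$.

It remains to show that $\Delta_k\neq0$ for very general $(X,x)$. Its fibre at the trivial bundle is $L_k/\fg(X-x)L_k$. We use the sewing construction of \cite{TUY89}, which does not require integrability. Take $x=\infty$ and $2g$ points of $\mathbb P^1$ with coordinates algebraically independent over $\mathbb Q$. The correlation functions of $L_k$ give a functional $\phi$ on $L_k^{\otimes(2g+1)}$, invariant under $\fg$-valued functions regular away from these points and equal to $1$ on the vacuum. Let $c_n$ be the copairing on the part of conformal weight $n$ of the self-dual module $L_k$. Glue the $2g$ points in pairs, smooth the nodes by equations $st=q_j$, and set
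\[
\tilde\phi(v)=\sum_{n_1,\dots,n_g\geqslant0}\phi(v\otimes c_{n_1}\otimes\dots\otimes c_{n_g})\,q_1^{n_1}\cdots q_g^{n_g}.
\]
For $\xi\in\fg$, the function $\xi s^at^b$ at a node acts by $q^b\xi s^{a-b}\otimes1+q^a\,1\otimes\xi t^{b-a}$. This operator kills $\sum_nc_nq^n$, by invariance of the pairing. Hence $\tilde\phi$ is invariant under the $\fg$-valued functions on the smoothed curve minus $x$. It is non-zero, since its value on the vacuum has constant term~$1$. The family is transversal to a boundary stratum of $\overline{\mathcal M}_{g,1}$ at a point generic over $\mathbb Q$. Its generic fibre is therefore the generic pointed curve over $\mathbb Q$. As the coinvariants are defined over $\mathbb Q$, they are non-zero for every $(X,x)$ which is generic over $\mathbb Q$.\qed

\medskip
For the pairs $(O,k)$ in the tables of \cite{Ye25}, the first condition imposed there gives $O_k=O$. For instance, for $\mathrm E_8$ the orbit $O_k$ is subregular when $-6\leqslant k\leqslant-1$. At the other extreme, let $G$ be simply laced and $m=1$. Then $V^k=L_k$ by \cite{GK07}. The first theorem gives $\Gamma_{\{0\}}\cD_k\neq0$, so $O_k$ is the zero orbit by \eqref{eq:iff}. The sheaf $\cE_k$ is then perfect and maximal Cohen--Macaulay. It is therefore a vector bundle on the whole of $\LS$.

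We have not computed the chiral homology of $\cV_{k,O}$ for $O\neq0$. That would require a vanishing theorem for non-tempered automorphic sheaves, which localization at the critical level does not detect. We also do not know whether (4) holds on every curve.

We close with the earlier work nearest to ours. Table~\ref{lit} lists other coefficients for which the cohomology of $\Bun$ twisted by $\cL^k$ has been determined.

\begin{table}[htb]
\caption{Related results}\label{lit}
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
Coefficients&Result&Reference\\\hline
flat line bundles, $G$ a torus&lattice chiral algebras&\cite{BD04,Bei06}\\
$\cO$, $k\geqslant0$&vanishing, Verlinde spaces&\cite{Tel98}\\
$\cD_k$&cohomology of differential operators&\cite{FT13}\\
$\Sym T$, $k>0$&equivariant Verlinde formula&\cite{HL16,AGP16}\\
Arthur sheaves, $X=\mathbb P^1$&modules over $L_k$&\cite{Ye25}\\\hline
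\end{tabular}
\end{table}

For $\mathrm{SL}_2$ our multiplicity $2^gm^{3g-3}$ is the dimension of the state spaces, in a generic flat background, of the field theories of Creutzig, Dimofte, Garner and Geer \cite{CDGG21}. Shan, Yan and Zhao \cite{SYZ25} also attach a nilpotent orbit of $\dg$ to an integer level, in their conjecture on the associated variety of $L_k$. The filtration of automorphic objects by orbits of the dual group is studied in \cite{Lys22,GLR26}.

\end{document}
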